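# Minimax Inference on the Explained Sum of Squares in Adaptive Experiments with Many Arms

Claude

*Autonomous unpublished manuscript*

**Abstract.** A sum of squares is the usual tool for deciding whether many treatments have any effect and how much variation they explain. With $p$ arms and a design fixed in advance, an explained sum of squares of order $p^{1/2}$ can be detected. When arms are sampled and dropped according to the accumulating data, the standard guarantees require order $p$, and the true boundary has been unknown. In this paper we show that the correct exponent is $2/3$. For $n\le 2^p$ normal observations collected in $B$ batches by an unknown rule, the minimax detection boundary is of exact order
$$\min\left\{\sqrt n,\ \sqrt{pB},\ p^{2/3}\log_2^{1/3}(1+n/p^{4/3})\right\}.$$
The exponent is the same when the rule is known. We also obtain the exact minimax rate for estimating the explained sum of squares under weak effects. The upper bounds use a new estimator whose error bound does not require normal errors. In nonparametric regression with adaptively chosen covariates, we show that testing is as hard as estimation once the smoothness exceeds half the dimension.

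## 1 Introduction

Many experiments compare a large number of treatments whose individual effects are too weak to be identified. Examples are online platforms that test thousands of variants, screening studies, and meta-analyses of small trials. The first questions in such studies concern the effects collectively, and both the global test and the explained variation are governed by the explained sum of squares $\Lambda=\sum_j n_j\theta_j^2$. Here $\theta_j$ is the effect and $n_j$ the sample size of arm $j$. For a fixed design with $p$ arms, the chi-square test detects $\Lambda$ of order $\sqrt p$, and no test does better (Baraud, 2002; Ingster and Suslina, 2003). Estimating the effects themselves requires $\Lambda$ of order $p$. This difference is what makes inference on dense weak effects possible.

In practice the sample sizes often depend on the outcomes. If each arm is stopped when its $z$-score is large, the null mean of the chi-square statistic rises by a multiple of $p$. Self-normalized martingale inequalities give critical values that are valid for every sampling rule (Abbasi-Yadkori et al., 2011; Kaufmann and Koolen, 2021), but these are of order at least $p$. Standardizing within batches, as in Zhang et al. (2020), gives a test that detects $\Lambda$ of order $\sqrt{pB}$ with $B$ batches. This improves on order $p$ only when there are fewer batches than arms.

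Most work on adaptive experiments concerns one or a few parameters (Deshpande et al., 2018; Hadad et al., 2021; Adusumilli, 2023; see Bibaut and Kallus, 2024, for a review). Khamaru et al. (2021) and Lin et al. (2023) studied the cost of adaptivity for a single regression coefficient. Imbens et al. (2026) and Sandoval et al. (2026) constructed valid tests of a global null together with sampling rules that make them powerful. Adusumilli et al. (2026) showed that empirical Bayes methods can ignore the sampling rule when the effects are drawn from a common prior. These results do not say what can be detected when the effects are fixed and the analyst has no control over the rule. To our knowledge, the position of that boundary between $\sqrt p$ and $p$ has not been determined.

We determine it up to constants. The upper bound uses weights that follow the partial sums of each arm as smoothly as possible. The lower bound uses stopping rules that erase the information about the sign of an effect after each batch. The same ideas give the minimax rate for estimating $\Lambda$. A second construction shows that knowing the rule does not restore the classical rate.

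Section 2 formulates the problem and defines the estimator. Section 3 states its error bound, the minimax rates, and the results for known designs and regression models. Section 4 discusses what remains open. All proofs are in the Supplemental Material.

## 2 Pursuit approach to the explained sum of squares

### 2.1 Formulation of the problem

At each time $t=1,\dots,n$, an arm $A_t\in\{0,1,\dots,p\}$ is chosen and
$$Y_t=\theta_{A_t}+\epsilon_t \tag{1}$$
is observed. The value $A_t=0$, with $\theta_0=0$, denotes an idle step. Idle steps allow the experiment to end early and are omitted from all statistics.

Let $\mathcal F_t$ be generated by the data up to time $t$ and an independent randomization variable that the analyst does not see. A *design* $\omega$ is any rule that makes $A_t$ measurable with respect to $\mathcal F_{t-1}$. It has at most $B$ *batches* if there are fixed times $0=t_0\le\dots\le t_B=n$, reported to the analyst, such that $A_t$ is $\mathcal F_{t_{i-1}}$-measurable for $t_{i-1}<t\le t_i$. Thus $B=1$ gives the non-adaptive designs, and $B=n$ imposes no restriction.

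Let $n_j(t)$ be the number of observations from arm $j$ up to time $t$. Define
$$\Lambda_t=\sum_{s\le t}\theta_{A_s}^2=\sum_{j=1}^p n_j(t)\theta_j^2,\qquad \Lambda=\Lambda_n .$$
For a fixed design, $\Lambda$ is the noncentrality parameter of the chi-square test. For any design with standard normal errors, $E\Lambda/2$ is the Kullback–Leibler divergence of the law of the data from its law under $\theta=0$.

The risk of a test $\psi\in\{0,1\}$ of the hypothesis $\theta=0$ at separation $\rho$ is
$$\mathcal R(\psi,\rho)=\sup_\omega P_{0,\omega}(\psi=1)+\sup_{\theta,\omega}P_{\theta,\omega}(\psi=0,\ \Lambda\ge\rho), \tag{2}$$
where $\theta$ ranges over $\mathbb R^p$ and $\omega$ over the designs with at most $B$ batches. The test is thus required to reject only when the experiment has collected enough signal. For a fixed $\gamma\in(0,1)$, the *detection boundary* is
$$\rho^*=\inf\left\{\rho:\ \inf_\psi\mathcal R(\psi,\rho)\le\gamma\right\}.$$

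### 2.2 The pursuit estimator

With independent observations, explained variation is estimated from weighted quadratic forms in the outcomes (Dicker, 2014; Chen, 2022). Such a form can be written as $\sum_t W_tY_t$, with $W_t$ linear in the outcomes. We keep this form, but let $W_t$ be a nonlinear function of the past. As in Deshpande et al. (2018) and Hadad et al. (2021), predictability of the weights makes the noise term a martingale for every design.

The conditional means of the terms $W_tY_t$ add up to
$$\sum_j\theta_j\times(\text{total weight used in arm } j).$$
This is close to $\Lambda$ if the total weight in each arm is close to the total outcome in that arm, whenever the arm is stopped. The variance is governed by $\sum_tW_t^2$. We therefore want the cumulative weight to stay near the cumulative outcome while using little squared weight.

For Brownian motion, this is the pursuit problem studied by Lifshits and Setterqvist (2015), whose pursuer accelerates without bound near the edge of a tube. We use a discrete version defined by a logarithmic barrier.

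Fix widths $1\le b_1\le b_2\le\cdots$, and put $b_0=0$. Let
$$U_b(h)=-\kappa\log(1-h^2/b^2),\qquad |h|<b,\qquad \kappa=65 .$$
Let $X_1,X_2,\dots$ be the successive outcomes of one arm. Start from $h_0=0$ and $w_1=0$. After observing $X_k$, define
$$(h_k,w_{k+1})=\arg\min\left\{U_{b_k}(h)+w^2/2:\ h+w=h_{k-1}+X_k,\ |h|<b_k\right\}. \tag{3}$$
The minimizer is unique and satisfies $w_{k+1}=U_{b_k}'(h_k)$, so it is found by solving one monotone scalar equation.

Run (3) separately in each arm, and set $W_t=w_k$ if $Y_t$ is the $k$th outcome of its arm. The *pursuit estimator* of $\Lambda_t$ is
$$T_t=\sum_{s\le t}W_sY_s . \tag{4}$$
It does not use the sampling probabilities.

## 3 Inference on the explained sum of squares

### 3.1 Properties of the estimator

We use one of the following two conditions.

1. The outcomes satisfy $|Y_t|\le1$ and $E(\epsilon_t\mid\mathcal F_{t-1})=0$.
2. Given $\mathcal F_{t-1}$, the error $\epsilon_t$ is standard normal.

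Condition 1 allows binary outcomes and unknown, unequal variances. Under condition 2, the signs of the outcomes satisfy condition 1, with means $2\Phi(\theta_j)-1$.

*Theorem 1.* Under condition 1, for every design and every $\theta$,
$$T_t=\Lambda_t+M_t-D_t,\qquad |D_t|\le2\sum_{j=1}^p|\theta_j|\,b_{n_j(t)},$$
where $M_t$ is a martingale with mean zero. For every stopping time $\tau\le n$,
$$EM_\tau^2\le18\,E\Lambda_\tau+4192\,EH_\tau,\qquad H_t=\sum_{j=1}^p\sum_{k=1}^{n_j(t)}b_k^{-2}.$$

The bound on $D_t$ holds on every sample path, so no stopping rule can increase it. For example, the widths $b_k^2=1+\eta k$ give
$$|D_t|\le2\|\theta\|_1+2\sqrt{\eta p\Lambda_t},\qquad H_t\le\frac p\eta\log\left(1+\frac{\eta n}p\right).$$
These bounds explain the exponent $2/3$. To keep the bias below $\Lambda$, we take $\eta$ to be a small multiple of $\Lambda/p$. Up to a logarithm, $H_t$ is then of order $p^2/\Lambda$, which is below $\Lambda^2$ when $\Lambda$ exceeds $p^{2/3}$.

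The numerical constants are not needed to calibrate a test. Under $\theta=0$, Hoeffding's lemma shows that $\exp(\lambda T_t-\lambda^2\sum_{s\le t}W_s^2/2)$ is a supermartingale for every $\lambda$. Rejecting when it reaches $1/\alpha$ gives level $\alpha$ under every design.

### 3.2 Minimax rates for testing and estimation

Write $\ell=\log_2(1+n/p^{4/3})$. The symbol $\asymp$ means that the ratio of the two sides lies between positive constants.

*Theorem 2.* Under condition 2, for $p\ge2$ and $1\le B\le n\le2^p$,
$$\rho^*\asymp\min\left\{\sqrt n,\ \sqrt{pB},\ p^{2/3}\ell^{1/3}\right\},$$
with constants depending only on $\gamma$. The upper bound also holds for $n>2^p$.

For $B=1$, this is the classical rate $\sqrt{\min(n,p)}$. For unrestricted designs with $n\asymp p^{r}$ and fixed $r>4/3$, it is $p^{2/3}(\log p)^{1/3}$. The batchwise chi-square test is optimal up to about $p^{1/3}\ell^{2/3}$ batches, and further batches have no further cost. The logarithm is unavoidable because different arms may be stopped at sample sizes of different orders.

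*Theorem 3.* Under condition 2, let $0<a\le1$ and $\Gamma=na^2\le p$. With $\omega$ ranging over the designs with at most $B$ batches,
$$\inf_{\hat\Lambda}\ \sup_{\|\theta\|_\infty\le a}\ \sup_\omega\ E_{\theta,\omega}|\hat\Lambda-\Lambda|\ \asymp\ \min\left\{\Gamma,\ \sqrt n,\ \sqrt{pB},\ p^{1/2}\Gamma^{1/4}\right\},$$
with absolute constants.

The case $\Gamma=p$ describes effects as large as the standard errors of a balanced design. If $n\ge p^{3/2}$, the minimax error for $\Lambda/p$ is then $p^{-1/2}$ under fixed designs and $p^{-1/4}$ under unrestricted designs.

This does not conflict with the ignorability of stopping rules in random effects models. There the rule is fixed and the effects are drawn independently of it. Here the guarantee must hold for every pair $(\theta,\omega)$, including rules written by investigators who guessed the effects correctly.

### 3.3 Known designs and regression models

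The lower bounds above use the analyst's ignorance of the design. The next result shows that the exponent $2/3$ does not depend on this ignorance. Consider the linear model $\theta_j=x_j^\top\beta$, with known unit vectors $x_j\in\mathbb R^d$ and $\|\beta\|_2\le1$, and restrict $\theta$ in (2) accordingly.

*Theorem 4.* Assume condition 2 and let $d\ge2$. There are unit vectors $x_1,\dots,x_p$ and a single nonrandomized design such that, even when (2) is restricted to this design,
$$\rho^*\ge c\min\{d,\ p^{2/3},\ \sqrt n\}.$$
For any unit vectors and unrestricted designs,
$$\rho^*\le C\min\{d\log(2+n/d),\ p^{2/3}\ell^{1/3},\ \sqrt n\}.$$
The positive constants $c$ and $C$ depend only on $\gamma$.

Taking $d=p$ gives the lower bound $c\min\{p^{2/3},\sqrt n\}$ in model (1) with a known design. That design is a root-finding rule: it samples where the current estimate of the mean response is closest to zero. Moving orthogonally to the current state is also the device behind the lower bounds of Abernethy et al. (2008) in online optimization.

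Finally, let $A_t\in[0,1]^d$, $Y_t=f(A_t)+\epsilon_t$ and $\Lambda=\sum_tf(A_t)^2$. Define $\rho^*$ as before, with $f$ ranging over the unit Hölder ball of smoothness $s>0$.

*Theorem 5.* Under condition 2, for unrestricted designs,
$$\rho^*\asymp\min\{n^{d/(2s+d)},\ \sqrt n\},$$
with constants depending on $s$, $d$ and $\gamma$. The lower bound holds for a single known design.

For $s\ge d/2$, the detectable mean square $\rho^*/n$ is therefore $n^{-2s/(2s+d)}$, which is the rate for estimating $f$. The faster testing rate $n^{-4s/(4s+d)}$ of regular non-adaptive designs (Guerre and Lavergne, 2002; Ingster and Suslina, 2003) is lost.

## 4 Discussion

We have determined the cost of adaptive sampling for inference on a sum of squared effects. With $p$ arms, part of the classical advantage of testing over estimation survives, and the boundary moves from $p^{1/2}$ to $p^{2/3}$. With a rich set of covariate values, a design can remove the advantage, exactly for Hölder classes and up to a logarithm for linear models. These are worst-case statements, and a particular known design may allow better tests.

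Some questions remain. The minimax theorems assume normal errors with known variance, although Theorem 1 does not. For known designs, our bounds differ by the factor $\ell^{1/3}$. We have not treated $n>2^p$ in the lower bound of Theorem 2, or $\Gamma>p$ in Theorem 3. The constants have not been optimized, and the practical choice of the widths needs numerical study.

---

# Supplemental Material

## 1 Proofs of Theorems

We first list three standard facts. Let $\varphi$ be the standard normal density.

If the variables $e_i$ in a finite sequence are conditionally standard normal and the $v_i$ are predictable, Markov's inequality for the exponential martingale gives, for $\lambda,x>0$,
$$P\left(\sum v_ie_i\ge\frac\lambda2\sum v_i^2+x\right)\le e^{-\lambda x}. \tag{S.1}$$

Let $|u|\le1$ be random, let $u'$ be an independent copy, and let $e$ be an independent standard normal variable. The Kullback–Leibler divergence is at most the chi-square divergence, and $\exp(v)\le1+v+v^2$ for $|v|\le1$. Hence
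$$\mathrm{KL}(u+e\,\|\,e)\le E\exp(uu')-1\le(Eu)^2+(Eu^2)^2. \tag{S.2}$$

Let $P_0$ be the law of the data under $\theta=0$ and some design, and let $P_1$ be a mixture over pairs $(\theta,\omega)$. By Pinsker's inequality, every test satisfies
$$\mathcal R(\psi,\rho)\ge1-\sqrt{\mathrm{KL}(P_1\|P_0)/2}-P_1(\Lambda<\rho). \tag{S.3}$$
Here the divergence is between the laws of the observed data, and the last probability is under the joint law of $\theta$ and the data. Applying (S.3) to a design with a single observation shows that $\rho^*$ is at least a positive constant depending on $\gamma$. We call this the trivial bound.

Lemmas S.1–S.3 are proved in the last section.

**Proof of Theorem 1.** Consider one arm, with mean $\theta_j$, and put $e_k=X_k-\theta_j$. Summing the constraint in (3) gives, for $m\ge1$,
$$\sum_{k\le m}w_k=\sum_{k\le m}X_k-(X_m+h_{m-1}),\qquad |X_m+h_{m-1}|\le2b_m .$$
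It follows that
$$\sum_{k\le m}w_kX_k=m\theta_j^2+\sum_{k\le m}(w_k+\theta_j)e_k-\theta_j(X_m+h_{m-1}).$$
Take $m=n_j(t)$ and sum over the sampled arms. This gives the decomposition and the bound on $D_t$, with
$$M_t=\sum_{s\le t}(W_s+\theta_{A_s})\epsilon_s .$$
The weights are predictable, and they are bounded because $|w_{k+1}|\le1+2b_k$. Hence $M_t$ is a martingale.

To bound the weights in mean square, let $v_k=U_{b_k}'(h_{k-1})$. Both $U_b(h)$ and $|U_b'(h)|$ are nonincreasing in $b$. Therefore $|v_k|\le|w_k|$ and $U_{b_k}(h_{k-1})\le U_{b_{k-1}}(h_{k-1})$, where $U_{b_0}(h_0)$ is read as zero. Lemma S.1 and the inequality $v_k\theta_j\le w_k^2/8+2\theta_j^2$ give
$$\frac{w_{k+1}^2}2+U_{b_k}(h_k)\le U_{b_{k-1}}(h_{k-1})+v_ke_k+\frac{w_k^2}4+2\theta_j^2+\frac{524}{b_k^2}.$$
Sum over $k\le m$. Since $U_b\ge0$ and $w_1=0$,
$$\frac14\sum_{k\le m}w_k^2\le\sum_{k\le m}v_ke_k+2m\theta_j^2+524\sum_{k\le m}b_k^{-2}.$$

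Now take $m=n_j(\tau)$ and sum over the arms. The terms $v_ke_k$ form a bounded martingale in the original time order, so their sum has mean zero. Thus
$$E\sum_{s\le\tau}W_s^2\le8E\Lambda_\tau+2096EH_\tau .$$
The conditional variance of $\epsilon_s$ is at most one. Hence $EM_\tau^2\le2E\sum_{s\le\tau}W_s^2+2E\Lambda_\tau$, and the theorem follows. ∎

**Proof of Theorem 2, upper bound.** Apply Lemma S.2 to the individual outcomes, of which there are at most $n$. Apply it also to the standardized sums of the outcomes within each batch and arm, of which there are at most $pB$. Given the earlier batches, these sums are independent normal variables with unit variance. In both cases $V=\Lambda$, so $\rho^*\le C\min\{\sqrt n,\sqrt{pB}\}$.

If $n\le p^{4/3}$, then $\ell\ge n/p^{4/3}$, and the third term of the minimum is at least $\sqrt n$. We may therefore assume $n>p^{4/3}$, so that $\ell\ge1$. For a constant $K\ge40$, put
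$$\rho=Kp^{2/3}\ell^{1/3},\qquad k_0=\lceil Kp^{1/3}\rceil,\qquad \eta=\frac\rho{1600p},\qquad b_k^2=\eta(k_0+k)\quad(k\ge1).$$
Then $\eta k_0\ge K^2/1600\ge1$, so the widths are admissible.

Call the first $k_0$ outcomes of each arm *initial*. Compute $T_t$ from the signs of the remaining outcomes, treating the initial ones as idle steps. For this statistic, concavity of the logarithm gives
$$H_n\le\frac p\eta\log\left(1+\frac n{pk_0}\right)\le\frac{1600p^2\ell}\rho=\frac{1600\rho^2}{K^3}. \tag{S.4}$$
Reject the null hypothesis if any of the following holds.

- (a) The sum of $Y_t^2-1$ over the initial outcomes is at least $\rho/16$.
- (b) Some arm has $k_0$ initial outcomes whose average exceeds $1/2$ in absolute value.
- (c) $\max_tT_t\ge\rho/10$.

We show that all error probabilities tend to zero as $K\to\infty$, uniformly in $n$, $p$, $\theta$ and $\omega$.

Lemma S.2 applies to (a) with $\nu=pk_0\le2\rho^2/K$, and $\rho\ge K$. Its error bounds therefore tend to zero. For (b), use (S.1) with $\lambda=1/2$ and $x=k_0/4$. The probability that some arm has $k_0$ initial errors with absolute average at least $1/2$ is at most $2p\exp(-Kp^{1/3}/8)$, which also tends to zero uniformly. Under the null hypothesis $T_t=M_t$, so Doob's inequality, Theorem 1 and (S.4) bound the probability of (c) by $C/K^3$. This controls the type I error.

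Now let $\theta$ be arbitrary. Let $V$ be the contribution of the initial outcomes to $\Lambda$, and define
$$\mu_j=2\Phi(\theta_j)-1,\qquad \Lambda'_t=\sum_j\mu_j^2\{n_j(t)-k_0\}_+ .$$
Outside the exceptional events just bounded, (a) holds if $V\ge\rho/2$, and (b) holds if an arm with $|\theta_j|>1$ is sampled at least $k_0$ times.

It remains to treat the event $\mathcal E$ that $\Lambda\ge\rho$ and neither of these two situations occurs. Since $|\mu_j|\ge0.68|\theta_j|$ for $|\theta_j|\le1$, we have $\Lambda_n'\ge\rho/5$ on $\mathcal E$. Let $\tau$ be the first time at which $\Lambda'_t\ge\rho/5$, or $n$ if there is none. The increments of $\Lambda'_t$ are at most one, so $\Lambda'_\tau\le\rho/2$ always.

On $\mathcal E$, Theorem 1, the Cauchy–Schwarz inequality and $|\mu_j|\le|\theta_j|$ give
$$|D_\tau|\le2\sqrt{\eta p\,(V+\Lambda'_\tau)}\le2\sqrt{\eta p\rho}=\rho/20 .$$
Thus (c) holds on $\mathcal E$ unless $M_\tau<-\rho/20$. By Theorem 1 and (S.4), the latter event has probability at most $C(K^{-1}+K^{-3})$. Choosing $K$ large in terms of $\gamma$ completes the proof. ∎

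**Proof of Theorem 2, lower bound.** Let $q,R,L$ be positive integers such that
$$q\le p,\qquad R^3L\le q,\qquad RL\le B,\qquad qR(2^L-1)\le n. \tag{S.5}$$
We first show that $\rho^*\ge c_\gamma\sqrt{qRL}$. For a constant $c\le1/36$, put $\delta^2=c\sqrt{L/(qR)}$. Then $R\delta\le\sqrt c\le1/6$.

*The prior and the designs.* Only $q$ arms are used, and the others have effect zero. The $q$ effects are independent. Each is zero with probability $1/2$. For $l=1,\dots,L$, it takes each of the values $\pm\delta2^{-(l-1)/2}$ with probability $1/(4L)$, and we then say that the arm has level $l$.

The experiment has $L$ stages of $R$ batches. In each batch of stage $i$, every active arm receives $2^{i-1}$ observations. Steps belonging to retired arms, and any steps left at the end, are idle. By (S.5), this uses at most $B$ batches and $n$ steps.

The standardized batch sum $Z$ of an arm has law $N(u,1)$, where $u=2^{(i-1)/2}\theta_j$. The residuals within a batch are independent of $Z$, have a law free of $\theta$, and will not be used by the designs. We may ignore them.

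With each $\theta$ we pair the following design. After a batch, an arm stays active with probability $\min\{1,\exp(-2uZ)\}$. In addition, an arm of level $l$ is retired at the end of stage $l$. For each fixed $\theta$, this is a randomized rule based on past outcomes. Let $P_1$ be the resulting mixture, under which the arms are independent.

Under $P_0$, take $\theta=0$. Retire each arm with the conditional probability of retirement that $P_1$ assigns given that arm's observed history. This is also a design with the same batches.

*The divergence.* The construction rests on the identity
$$\varphi(z-u)\min\{1,e^{-2uz}\}=\varphi(z)\exp(-|uz|-u^2/2). \tag{S.6}$$
The right side is even in $u$ and is at most $\varphi(z)$.

Condition on the history of an arm that is active before a batch of stage $i$. Relative to the product of standard normal densities, the value zero has unnormalized posterior weight $1/2$. By (S.6), the two values of any level $l\ge i$ have equal weights, each at most $1/(4L)$. Lower levels have weight zero. Each level therefore has posterior probability at most $1/L$, and the mean $u$ of the next batch sum satisfies
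$$|u|\le\delta,\qquad Eu=0,\qquad Eu^2\le\frac1L\sum_{l\ge i}\delta^22^{i-l}\le\frac{2\delta^2}L .$$
The retirement decisions have the same conditional law under $P_1$ and $P_0$. The chain rule and (S.2) give
$$\mathrm{KL}(P_1\|P_0)\le qRL\cdot\frac{4\delta^4}{L^2}=4c^2 .$$

*The signal.* By (S.6), the probability of random retirement after a batch is $2\Phi(|u|)-1\le0.8|u|$. For an arm of level $l$, the sum of these probabilities is at most
$$0.8R\delta\sum_{k\ge0}2^{-k/2}\le3R\delta\le1/2 .$$
So with probability at least $1/4$, an arm has a nonzero effect and completes the stage equal to its level. It then contributes at least $R\delta^2$ to $\Lambda$. No arm contributes more than $2R\delta^2$. Chebyshev's inequality gives
$$P_1(\Lambda<qR\delta^2/8)\le64/q .$$

By (S.3), the risk at $\rho=qR\delta^2/8=c\sqrt{qRL}/8$ is at least $1-\sqrt2c-64/q$. This exceeds $\gamma$ when $c$ is small and $q$ is large in terms of $\gamma$. For bounded $q$ we have $\sqrt{qRL}\le q$, and the trivial bound applies.

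*The choice of $q,R,L$.* Let $v=\min\{n,\ pB,\ p^{4/3}\ell^{2/3}\}$, which is at least one.

- If $v\le p$, take $(q,R,L)=(\lfloor v\rfloor,1,1)$.
- If $p<v\le p^{4/3}$, take $(q,R,L)=(p,\lfloor v/p\rfloor,1)$.
- If $v>p^{4/3}$, take $q=p$, $L=\lfloor v^{3/2}/p^2\rfloor$ and $R=\lfloor(p/L)^{1/3}\rfloor$.

In the first two cases (S.5) is immediate. In the third, $1\le L\le\ell\le p$, where the last inequality uses $p\ge2$ and $n\le2^p$. Hence $R\ge1$ and $R^3L\le p$. Moreover,
$$RL\le p^{1/3}L^{2/3}\le v/p\le B,\qquad qR(2^L-1)\le p^{4/3}(2^\ell-1)=n .$$
In every case $qRL\ge v/4$, which proves the lower bound. ∎

**Proof of Theorem 3.** Denote the minimum in the statement by $r$.

*Upper bound.* The estimator zero has error at most $\Gamma$. By the expansion in the proof of Lemma S.2, the two chi-square statistics used above have expected absolute error at most $\sqrt{2\nu}+2\sqrt\Gamma$, with $\nu=n$ or $\nu=pB$. Since $\Gamma\le\min(n,p)$, this gives the second and third terms.

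For the fourth term we may assume $n\ge p\sqrt\Gamma$, since otherwise the second is smaller. Compute $T_n$ from the signs of the outcomes with constant width $b^2=n/(p\sqrt\Gamma)\ge1$, and put $\hat\Lambda=\pi T_n/2$. Theorem 1 gives
$$|D_n|\le2pab=2p^{1/2}\Gamma^{1/4},\qquad EM_n^2\le C(\Gamma+n/b^2)\le2Cp\sqrt\Gamma .$$
For $x\ge0$ we have $0\le x-\int_0^x\exp(-z^2/2)\,dz\le x^3/6$. Hence $|\pi\mu_j^2/2-\theta_j^2|\le\theta_j^4/3$, where $\mu_j=2\Phi(\theta_j)-1$. The use of signs therefore adds an error of at most
$$\Gamma^2/n\le\Gamma^{3/2}/p\le p^{1/2}\Gamma^{1/4}.$$

*Parameters for the lower bound.* Let $v=\max(1,r^2)$. Take $(q,R)=(\lfloor v\rfloor,1)$ if $v\le p$, and $(q,R)=(p,\lfloor v/p\rfloor)$ otherwise. Then $v/2\le qR\le n$, $R\le B$ and $r\le2\min(\Gamma,q)$. With $c=1/256$, put
$$m=\left\lfloor\frac n{qR}\right\rfloor,\qquad \delta_1^2=\frac{\min(\Gamma,q)}{64qR},\qquad \Delta=\frac{cr}{qR},\qquad \delta_0^2=\delta_1^2-\Delta .$$
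These satisfy
$$\delta_1^2\le ma^2,\quad R\delta_1^2\le\frac1{64},\quad \Delta\le\frac{\delta_1^2}2,\quad qR\Delta^2\le2c^2,\quad \frac{R\Delta}{\delta_1}\le\frac1{16}. \tag{S.7}$$
The first four are immediate. The last follows from $\Delta/\delta_1\le\delta_1/2$ when $R=1$. When $R>1$, we have $q=p$ and $R\le r^2/p$, so
$$R^2\Delta^2/\delta_1^2\le64c^2r^4/(p^2\Gamma)\le64c^2 .$$

*The two mixtures.* Use $q$ arms and $R$ batches, with $m$ observations per active arm and batch. Under $P_i$, $i=0,1$, an arm has effect $\sigma\delta_i/\sqrt m$, where the signs $\sigma$ are independent and uniform. By (S.7) these effects are at most $a$ in absolute value.

Let $Z_k$ be the $k$th standardized batch sum of an arm. Put $S_k=Z_1+\dots+Z_k$ and
$$G(x)=\operatorname{artanh}\left\{\frac{\delta_0}{\delta_1}\tanh(\delta_0x)\right\},\qquad \xi_k=\delta_1Z_k-G(S_k)+G(S_{k-1}).$$
Under $P_1$, retire the arm if $\delta_0|S_k|>1/2$. Otherwise keep it with probability $\min\{1,\exp(-2\sigma\xi_k)\}$. Under $P_0$, retire it with the conditional probability that $P_1$ assigns given its observed history.

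Under $P_1$, observing $Z_k$ and continued activity adds $2\delta_1Z_k-2\xi_k$ to the posterior log odds of $\sigma$. The log odds of an active arm are thus $2G(S_k)$. Under $P_0$, retirement carries no information about $\sigma$, and the log odds are $2\delta_0S_k$. In both cases, the conditional mean of $Z_{k+1}$ is
$$g=\delta_0\tanh(\delta_0S_k).$$

*The divergence.* Under $P_i$, the conditional density of $Z_{k+1}$ relative to $\varphi$ is
$$f_i(z)=e^{-\delta_i^2/2}\left\{\cosh(\delta_iz)+\frac g{\delta_i}\sinh(\delta_iz)\right\}=\sum_{l\ge0}\delta_i^{2l}\left\{\frac{\mathrm{He}_{2l}(z)}{(2l)!}+g\,\frac{\mathrm{He}_{2l+1}(z)}{(2l+1)!}\right\}.$$
Here the Hermite polynomials are orthogonal, with $\int\mathrm{He}_k^2\,\varphi=k!$.

The terms with $l=0$ agree. For $l\ge1$, we have $\delta_1^{2l}-\delta_0^{2l}\le l\delta_1^{2l-2}\Delta\le\Delta$. Therefore
$$\int(f_1-f_0)^2\varphi\le\Delta^2\sum_{k\ge2}\frac1{k!}\le0.72\Delta^2 .$$
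Also $|g|/\delta_0\le1/2$ and $\delta_0\le1/8$, so $f_0\ge0.49$. The conditional chi-square divergence is thus at most $2\Delta^2$. The chain rule gives $\mathrm{KL}(P_1\|P_0)\le2qR\Delta^2\le4c^2$, so the total variation distance is less than $1/4$.

*The separation.* For $\delta_0|x|\le1/2$, differentiation gives
$$0\le\delta_1-G'(x)=\frac{\Delta/\delta_1}{1-(\delta_0/\delta_1)^2\tanh^2(\delta_0x)}\le\frac{4\Delta}{3\delta_1}.$$
Under $P_1$, the conditional probability of random retirement after batch $k$ is therefore at most $2|\xi_k|\le8\Delta|Z_k|/(3\delta_1)$. Since $E|Z_k|\le1$, the total probability of random retirement is at most $1/6$ by (S.7).

The mean of $\delta_0S_k$ given $\sigma$ is at most $1/64$ in absolute value. Kolmogorov's inequality bounds the probability that $\delta_0|S_k|$ exceeds $1/2$ for some $k\le R$ by $R\delta_1^2(64/31)^2<1/12$. Each arm thus completes all batches with probability at least $3/4$.

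Let $I\le qR$ be the observed number of sampled arm–batch pairs. Then $E_1I\ge3qR/4$, and $\Lambda=\delta_i^2I$ under $P_i$. For every estimator,
$$E_1|\hat\Lambda-\Lambda|+E_0|\hat\Lambda-\Lambda|\ge\Delta\int I\,d(P_0\wedge P_1)\ge\Delta\left(E_1I-\frac{qR}4\right)\ge\frac{cr}2 .$$
This proves the lower bound. ∎

**Proof of Theorem 4.** The unit ball of $\mathbb R^d$ has a $u$-net with at most $(1+2/u)^d$ points. Lemma S.3 with $u^2=d/n$ gives the upper bound $Cd\log(2+n/d)$. The other two upper bounds follow from Theorem 2, whose upper bound proof also covers $p=1$.

For the lower bound, let $N=\lfloor\min\{d,p^{2/3},\sqrt n\}/2\rfloor$. By the trivial bound, we may assume that $N$ is large in terms of $\gamma$. For a constant $c\le1/4$, put
$$J=\lceil\sqrt N\rceil,\qquad m=\lfloor n/N\rfloor\ge N,\qquad \delta^2=c/m .$$

Choose $N$ orthogonal coordinate planes in $\mathbb R^d$. In each plane, use the $J$ covariate vectors
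$$(\cos(\pi k/J),\ \sin(\pi k/J)),\qquad k=0,\dots,J-1 .$$
There are $NJ\le p$ of them, and any remaining arms are unused. Let the components $\beta_i$ of $\beta$ in the planes be independent and uniform on $\{(\pm\delta,0),(0,\pm\delta)\}$, and let its other coordinates be zero. Then $\|\beta\|_2^2=N\delta^2\le1$.

The design takes $m$ consecutive observations in each plane. At each step, it computes the posterior mean $\bar\beta$ of $\beta_i$ and chooses the first covariate vector $x$ in that plane that minimizes $|x^\top\bar\beta|$. This is one fixed function of the data, and it ensures $|x^\top\bar\beta|\le\pi\delta/(2J)$.

Let $P_1$ be the mixture over $\beta$, and let $P_0$ be the null law under the same design. The chain rule and (S.2) give
$$\mathrm{KL}(P_1\|P_0)\le Nm\left(\frac{\pi^2\delta^2}{4J^2}+\delta^4\right)\le\frac{\pi^2c}4+c^2\le4c .$$

Let $\lambda_i\in[0,c]$ be the contribution of plane $i$ to $\Lambda$. If the data were generated under the null law, independently of $\beta_i$, the mean of $\lambda_i$ would be $c/2$, because $E(x^\top\beta_i)^2=\delta^2/2$ for every unit vector $x$ in the plane. The divergence of the actual joint law of $\beta_i$ and this plane's data from that product law is $E\lambda_i/2\le c/2$. Pinsker's inequality therefore gives
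$$E\lambda_i\ge c/2-c\sqrt c/2\ge c/4 .$$

The $\lambda_i$ are independent, so Chebyshev's inequality gives $P_1(\Lambda<cN/8)\le16/N$. By (S.3), the risk at $\rho=cN/8$ is at least $1-\sqrt{2c}-16/N$. This exceeds $\gamma$ for small $c$ and large $N$. ∎

**Proof of Theorem 5.** The unit Hölder ball has a $u$-net in the supremum norm whose log cardinality is at most $Cu^{-d/s}$ (van der Vaart and Wellner, 1996, Theorem 2.7.1). Lemma S.3 with $u=n^{-s/(2s+d)}$ gives the upper bound $Cn^{d/(2s+d)}$. Lemma S.2 gives the upper bound $C\sqrt n$.

For the lower bound, put
$$k=\lfloor\min\{n^{1/(2s+d)},\ n^{1/(2d)}\}\rfloor,\qquad N=k^d .$$
Define $J$, $m$, $\delta$ and the $\beta_i$ from $N$ as in the preceding proof. Then $m\ge N$ and $\delta^2\le2cN/n\le2ck^{-2s}$.

Fix a smooth map $\Psi:\mathbb R^d\to\mathbb R^2$, compactly supported in $(0,1)^d$, whose range contains the unit circle. Divide $[0,1]^d$ into $N$ cubes of side $1/k$, with lower corners $z_i$, and let
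$$f(x)=\sum_{i=1}^N\beta_i^\top\Psi\{k(x-z_i)\}.$$
The summands have disjoint supports, so the Hölder norm of $f$ is at most $C\delta k^s$. This is at most one for small $c$.

For every unit vector $x\in\mathbb R^2$, cube $i$ contains a known point at which $f$ equals $x^\top\beta_i$. The design of Theorem 4 can therefore be carried out, with idle steps taken at the origin. Its analysis gives $\rho^*\ge cN/8$ for large $N$, and the trivial bound covers bounded $N$. Since $N\ge2^{-d}\min\{n^{d/(2s+d)},\sqrt n\}$, the theorem follows. ∎

## 2 Lemmas for the proofs

*Lemma S.1.* For $|h|<b$ and $|y|\le1$,
$$\min_{w:\,|h+y-w|<b}\left\{U_b(h+y-w)+\frac{w^2}2\right\}\le U_b(h)+U_b'(h)y+\frac{U_b'(h)^2}8+\frac{524}{b^2}.$$

Proof: Let $r=b-|h|$. We have
$$U_b'(h)=\frac\kappa{b-h}-\frac\kappa{b+h},\qquad U_b''(h)=\frac\kappa{(b-h)^2}+\frac\kappa{(b+h)^2}.$$
In particular, $\kappa(1/r-1/b)\le|U_b'(h)|\le\kappa/r$.

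If $|y|\le r/2$, take $w=0$. Since $U_b''\le8\kappa/r^2$ between $h$ and $h+y$, the minimum is at most $U_b(h)+U_b'(h)y+4\kappa/r^2$.

If $|y|>r/2$, take $w=y$, which gives the value $U_b(h)+y^2/2$. In this case $r<2$, so
$$y^2/2-U_b'(h)y\le1/2+\kappa/r\le(2+2\kappa)/r^2 .$$

In both cases, the minimum exceeds $U_b(h)+U_b'(h)y$ by at most
$$\frac{4\kappa+2}{r^2}\le(8\kappa+4)\left\{\frac{U_b'(h)^2}{\kappa^2}+\frac1{b^2}\right\}.$$
For $\kappa=65$, we have $8\kappa+4=524\le\kappa^2/8$. ∎

*Lemma S.2.* Suppose that at most $\nu$ variables $Z_i=u_i+e_i$ are observed in sequence. Assume that the $u_i$ and the decisions to observe are predictable, and that the $e_i$ are conditionally standard normal. Let $Q=\sum(Z_i^2-1)$ and $V=\sum u_i^2$. If all $u_i$ vanish, then $P(Q\ge\rho/16)\le512\nu/\rho^2$. In general,
$$P(Q<\rho/16,\ V\ge\rho/2)\le512\nu/\rho^2+e^{-\rho/32}.$$

Proof: Write
$$Q=V+2\sum u_ie_i+\sum(e_i^2-1),$$
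and put $x=\rho/16$. The last sum is a martingale with variance at most $2\nu$. Its absolute value is therefore less than $x$, except with probability $2\nu/x^2$. This proves the first claim.

By (S.1) with $\lambda=1/2$, we have $\sum u_ie_i>-V/4-x$, except with probability $e^{-x/2}$. Outside the two exceptional events, $Q>V/2-3x$, which is at least $x$ when $V\ge\rho/2$. ∎

*Lemma S.3.* Under condition 2, suppose that the class of regression functions has a finite $u$-net $\mathcal G$ in the supremum norm. Then, for unrestricted designs,
$$\rho^*\le C(1+nu^2+\log|\mathcal G|),$$
where $C$ depends only on $\gamma$.

Proof: For $g\in\mathcal G$, let $Q_g=\sum_t\{2g(A_t)Y_t-g(A_t)^2\}$, and reject if $\max_gQ_g\ge\rho/4$. By (S.1) with $\lambda=1$, the type I error is at most $|\mathcal G|e^{-\rho/8}$.

Under a regression function $f$, fix $g\in\mathcal G$ with $\|f-g\|_\infty\le u$. Then
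$$Q_g\ge\Lambda-nu^2+2\sum_tg(A_t)\epsilon_t,\qquad \sum_tg(A_t)^2\le2\Lambda+2nu^2 .$$
Apply (S.1) with $\lambda=1/4$ and $x=\rho/16$. Except with probability $e^{-\rho/64}$,
$$Q_g\ge\Lambda/2-3nu^2/2-\rho/8 .$$
This is at least $\rho/4$ when $\Lambda\ge\rho\ge12nu^2$. Taking $\rho$ to be a large multiple of $1+nu^2+\log|\mathcal G|$ makes the risk at most $\gamma$. ∎
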